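# Monodromy of Fuchsian Equations with Prescribed Exponents on Punctured Riemann Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which representations of a punctured surface group are monodromies of a second order Fuchsian equation with prescribed exponents and no apparent singularities. For non-elementary representations in positive genus, the necessary trace condition is shown to be sufficient, apart from one explicit family on the twice punctured torus. The same holds in genus zero when the traces of simple closed curves are unbounded. For cusps and orbifold points, a necessary and sufficient condition is obtained in every genus.

## 1. Introduction

Consider a compact Riemann surface $X$ of genus $g$ with $n\ge1$ marked points $p_1,\dots,p_n$, and a Fuchsian equation which is singular only at these points:
$$
y''+Q\,y=0,\qquad Q=\frac{1-\theta_i^2}{4z^2}+O\Big(\frac1z\Big)\quad\text{at }p_i=\{z=0\}. \tag{1}
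$$
Here $y$ is a local section of $K^{-1/2}$, where $K$ is the canonical bundle, and $2Q$ transforms as a projective connection. The number $\theta_i\in\mathbf C$, defined up to sign, is called the *exponent* at $p_i$. The ratio $f$ of two solutions is the developing map of a projective structure, and its continuation defines the *monodromy* $\rho$, with values in $PSL_2(\mathbf C)$.

Fix the exponents, and let $X$ and the $p_i$ vary. The equations then depend on $6g-6+2n$ parameters, and so do the representations with the corresponding local monodromies. The problem of deciding which representations occur goes back to Poincaré [14].

For closed surfaces, Gallo, Kapovich and Marden [7] proved that the monodromies are the non-elementary representations which lift to $SL_2(\mathbf C)$. In Section 12.2 of [7] they asked for the analogue with punctures, in particular for punctured spheres. Luo [12] showed that the monodromy map is a local biholomorphism under a non-resonance condition. Gupta [10], and Faraco and Gupta [5], characterized the representations which occur for *some* exponents. Their constructions produce the exponents, which the monodromy fixes only up to integers. Nascimento [13] discussed the problem of making the exponents minimal. Le Fils [11b] treated prescribed exponents when all local monodromies are trivial. To our knowledge, the problem with prescribed exponents and non-trivial local monodromies has remained open, even for cusps ($\theta_i=0$).

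In this paper we use an idea from Guzzetti's study of the poles of Painlevé VI transcendents [9]. When the monodromy around two merging singularities has trace $-2\cosh 2\pi\nu<-2$, the leading term of the reciprocal of the transcendent depends on the small variable $x$ only through $x^{2i\nu}$. Its zeros therefore form geometric progressions tending to $x=0$, and they locate the poles. We apply this mechanism to all the nodes of a degenerate curve at once. A plumbing parameter $x$ enters the monodromy through a power $x^\sigma$. If $\sigma$ is not real, the equation $x^\sigma=\mathrm{const}$ has arbitrarily small solutions. In projective coordinates there are no correction terms, so each such solution gives an equation (1) exactly.

The main work is to find a pants decomposition on which every $\sigma$ is non-real. Gluing along loxodromic curves, and producing such curves by Dehn twists, are techniques of [7]; see also [3]. Those constructions rely on a handle, which is not available on the sphere. They also meet a new obstruction on the twice punctured torus.

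### 1.1 Admissible Representations and main Results of the Paper

Let $S$ be an oriented surface of genus $g$ with $n\geq1$ punctures, and let $c_i$ be a loop around the $i$-th puncture. We assume $3g-3+n\ge1$. A representation $\rho:\pi_1(S)\to PSL_2(\mathbf C)$ *is the monodromy* of (1) if it becomes so, up to conjugation, under an orientation preserving identification of $S$ with $X\setminus\{p_i\}$ which respects the labels.

The solutions of (1) have local exponents $(1\pm\theta_i)/2$. Hence the monodromy of an equation without apparent singularities is **admissible for** $\theta=(\theta_1,\dots,\theta_n)$, in the following sense:

* (A1) $\rho(c_i)\neq1$ for every $i$;
* (A2) $\rho$ has a lift to $SL_2(\mathbf C)$ in which $c_i$ has trace $-2\cos\pi\theta_i$ for every $i$.

An element is *loxodromic* if its trace is not in $[-2,2]$. A representation is **elementary** if it is conjugate into $PSU(2)$, or preserves a set of one or two points of $\mathbf{CP}^1$. It is **unbounded** if $|\mathrm{tr}\,\rho(\gamma)|$ is unbounded as $\gamma$ ranges over the simple closed curves. In positive genus, every non-elementary representation is unbounded (Section 4.3).

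Finally, $\rho$ is **exceptional** if $(g,n)=(1,2)$ and there are standard generators, with $aba^{-1}b^{-1}=c_2c_1$, and three involutions $J_1,J_2,J_3\in PSL_2(\mathbf C)$ such that
$$
\rho(a)=J_2J_3,\qquad \rho(b)=J_3J_2J_1J_2,\qquad \rho(c_1)=\rho(c_2)=J_1J_2J_3. \tag{2}
$$
Every triple of involutions defines a representation in this way, and a generic triple gives a non-elementary one. The family is analogous to the pentagon representations of genus two found by Le Fils [11a].

**Theorem 1.** *Let $\theta\in\mathbf C^n$ be arbitrary. Let $\rho$ be admissible for $\theta$, non-elementary and not exceptional. If $g=0$, assume also that $\rho$ is unbounded. Then $\rho$ is the monodromy of an equation (1) with exponents $\theta$, on infinitely many non-isomorphic pointed surfaces.*

*More precisely, there are a curve with $3g-3+n$ nodes, plumbing coordinates at the nodes, and constants $d_e,\sigma_e\in\mathbf C$ with $\mathrm{Im}\,\sigma_e<0$, such that the surface with plumbing parameters*
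$$
x_e=\exp\Big\{\frac{d_e+2\pi i\,k_e}{\sigma_e}\Big\},\qquad e=1,\dots,3g-3+n, \tag{3}
$$
*carries such an equation whenever all the integers $k_e$ are sufficiently large.*

If only the signs in (A2) fail, one apparent singularity is enough. More generally:

**Corollary.** *Let $\rho$ satisfy the hypotheses of Theorem 1, with (A2) weakened to $\mathrm{tr}^2\rho(c_i)=4\cos^2\pi\theta_i$. Let $l_1,\dots,l_r$ be positive integers whose sum is even if (A2) holds, and odd otherwise. Then $\rho$ is the monodromy of an equation with exponents $\theta_i$ at the $p_i$ and exactly $r$ further singularities, which are apparent and have exponents $l_j+1$.*

The exceptional family cannot be included in Theorem 1.

**Theorem 2.** *Let $\rho$ be exceptional, non-elementary and admissible for $(\theta_1,\theta_2)$. Then $\theta_1+\theta_2$ or $\theta_1-\theta_2$ is an odd integer. If this integer is $\pm1$, then $\rho$ is not the monodromy of any equation (1) with these exponents.*

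In the classical range of exponents, the answer is complete.

**Theorem 3.** *Let $0\le\theta_i<1$ and $\sum\theta_i<2g-2+n$.*

*(a) Let $g\ge1$. Then $\rho$ is the monodromy of an equation (1) with exponents $\theta$ if and only if it is admissible, non-elementary and not exceptional.*

*(b) Let $g=0$ and $\theta_i\in\{0,\frac12,\frac13,\dots\}$. Then $\rho$ is such a monodromy if and only if it is admissible, non-elementary, and maps some simple closed curve to a loxodromic element.*

Theorem 3 thus describes the monodromies of projective structures on all orientable hyperbolic 2-orbifolds of finite area with at least one cusp or cone point, other than the rigid triangle orbifolds.

**Remark.** The last condition in (b) does not follow from the others. When $\sum\theta_i<1$, Deroin and Tholozan [2] constructed non-elementary representations in $PSL_2(\mathbf R)$ which send the $c_i$ to rotations of angle $2\pi\theta_i$, and which send no simple closed curve to a hyperbolic element. For $\theta=(\frac12,\frac17,\frac17,\frac17)$ they are admissible, because the zero trace at $c_1$ leaves the other signs free. By Theorem 3 they are not monodromies. In particular, the hypothesis for $g=0$ in Theorem 1 cannot be dropped.

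Three cases are not decided here: elementary representations outside the range of Theorem 3; bounded representations in genus zero outside the range of Theorem 3(b); and exceptional representations for which the odd integer of Theorem 2 is not $\pm1$.

In Section 2 we compute the plumbing parameters and state the result on pants decompositions. Section 3 compares the simplest case with [9]. Sections 4 to 7 contain the remaining proofs.

## 2. Plumbing Parameters in terms of Monodromy Data

The building block is Riemann's theorem on the hypergeometric equation.

**Lemma 1.** *Let $\rho$ be an irreducible $SL_2(\mathbf C)$-representation of a pair of pants, with boundary traces $-2\cos\pi\theta_j$, $j=1,2,3$. Then its projectivization is the monodromy of an equation (1) on $\mathbf{CP}^1$ with three singular points and exponents $\theta_j$.*

*Proof:* There is an equation on $\mathbf{CP}^1$ with any three given exponents. Its linear monodromy has the same boundary traces as $\rho$. These three traces determine the character of a free group of rank two [8b], and an irreducible representation is determined by its character. $\square$

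**Proposition 1.** *Cut $S$ along disjoint simple closed curves $\gamma_e$. Suppose that on each piece, regarded as a punctured surface, the restriction of $\rho$ is the monodromy of a Fuchsian equation. Suppose that the two punctures coming from $\gamma_e$ have the same non-real exponent $\sigma_e$, whose sign is chosen so that $\mathrm{Im}\,\sigma_e<0$. Then there are coordinates at these punctures, and constants $d_e$, such that for large $k_e$ the surface plumbed with the parameters (3) carries a Fuchsian equation with monodromy $\rho$. Its singular points and exponents are the remaining ones of the pieces.*

*Proof:* For each piece, choose one lift to the universal cover of $S$, and a developing map on it which is equivariant for the restriction of $\rho$. Translating by $\pi_1(S)$ gives a $\rho$-equivariant family of maps on all the lifted pieces.

Fix $e$, drop the index, and consider one lift of $\gamma$, with stabilizer $\langle\gamma\rangle$. Choose the coordinate $w$ on the target so that $\rho(\gamma)$ is $w\mapsto e^{2\pi i\sigma}w$.

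Since $\sigma\notin\mathbf Z$, Frobenius' method gives local coordinates $z,z'$ at the two punctures in which suitable ratios of solutions are exactly $z^\sigma$ and $z'^{-\sigma}$. We label the punctures so that $\gamma$ turns positively around $z=0$ and negatively around $z'=0$. Write $z=e^{2\pi iu}$ and $z'=e^{2\pi iu'}$, so that $\gamma$ acts by $u\mapsto u+1$ and $u'\mapsto u'-1$.

Because $|e^{2\pi i\sigma}|\ne1$, the Möbius maps commuting with $\rho(\gamma)$ are the dilations. Hence the two developing maps adjacent to the chosen lift are
$$
f=h\,e^{2\pi i\sigma u},\qquad f^*=h^*\,e^{-2\pi i\sigma u'},\qquad h,h^*\in\mathbf C^*.
$$
Identify $u+u'=\tau$, which covers the plumbing $zz'=x=e^{2\pi i\tau}$. The two maps agree on the overlap exactly when
$$
e^{2\pi i\sigma\tau}=h^*/h. \tag{4}
$$
With $d=\log(h^*/h)$, the solutions are $2\pi i\tau=(d+2\pi ik)/\sigma$, $k\in\mathbf Z$. Since $\mathrm{Im}(1/\sigma)>0$, we have $x\to0$ as $k\to+\infty$. So the plumbing is defined for large $k$.

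Make this identification for every $e$, and extend it by the action of $\pi_1(S)$. We obtain a Riemann surface with a free action of $\pi_1(S)$ and a locally injective, $\rho$-equivariant holomorphic map to $\mathbf{CP}^1$. This surface is equivariantly homeomorphic to the universal cover of $S$: take the identity on the truncated pieces, and interpolate on the strips between them. The quotient is the plumbed surface, and the Schwarzian derivative of the map gives the required equation. Nothing has changed near the remaining singular points. $\square$

The curves to which Proposition 1 will be applied are provided by the following result.

**Proposition 2.** *Let $\rho$ be non-elementary, unbounded and not exceptional, and let (A1) hold. Then $S$ has a pants decomposition whose $3g-3+n$ curves have loxodromic images, and such that $\rho$ is irreducible on every pair of pants.*

*Proof:* Section 4.

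## 3. Example of the Heun Equation

Let $(g,n)=(0,4)$, so that (1) is the Heun equation. Suppose that, in the lift (A2), the curve around the first two punctures has trace $-2\cosh2\pi\nu$ with $\nu>0$, and that both pairs of pants are irreducible. We may take $\sigma=-2i\nu$, and (3) becomes
$$
x_k=x_0\,e^{-k\pi/\nu}.
$$
The linear problem of Painlevé VI reduces to a Heun equation at a pole of the transcendent, and $e^{-\pi/\nu}$ is the ratio found for the poles in Theorem 1 of [9]. There the progression is a first approximation, because the variable is the position of the moving singular point. Here it is exact, because the variable is the plumbing parameter in the coordinates $z,z'$. This example is not used below.

## 4. Proof of Proposition 2

In this section $\rho$ denotes a lift to $SL_2(\mathbf C)$, which exists because $\pi_1(S)$ is free. Capital letters denote the images of the corresponding loops. Vectors are identified with points of $\mathbf{CP}^1$, and $e_1,e_2$ is the standard basis. Let $\mathcal N$ be the group of diagonal and antidiagonal matrices. An elementary group containing a loxodromic element either fixes one of its two fixed points, or preserves the pair.

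Call a piece *good* if it is an irreducible pair of pants, or if it satisfies the hypotheses of Proposition 2. By induction on $3g-3+n$, it is enough to find one non-peripheral simple closed curve with loxodromic image whose complementary pieces are good. Condition (A1) is inherited automatically.

### 4.1 Separating curves

**Lemma 2.** *Let $\gamma$ be a separating simple closed curve.*

*(a) If $\rho$ is reducible on one side of $\gamma$, then an eigenvalue of $\rho(\gamma)$ is a product of eigenvalues of some of the $C_i$. Hence there is $M\ge2$, depending only on the traces of the $C_i$, such that $|\mathrm{tr}\,\rho(\gamma)|>M$ implies that both sides are irreducible.*

*(b) Suppose that $\rho$ is irreducible, that $\rho(\gamma)$ is loxodromic, and that both sides have non-abelian image. Then $\rho$ is unbounded. If $g\geq1$, the traces of non-separating curves are unbounded.*

*Proof:* (a) The action on the invariant line is a homomorphism to $\mathbf C^*$, and $\gamma$ is homologous to the sum of the peripheral loops on that side.

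(b) Put the base point on $\gamma$ and write $\rho(\gamma)=D=\mathrm{diag}(\lambda,\lambda^{-1})$. Each side has a fundamental group generated by simple loops. If $g\ge1$, let the first side have positive genus, and take its generators non-separating.

Neither side is diagonal, and the two sides are not both upper triangular or both lower triangular. So, after exchanging $e_1$ and $e_2$ if necessary, there are a generator $x$ of the first side and a generator $y$ of the second with $X_{12}\ne0$ and $Y_{21}\neq0$.

One of $xy$, $xy^{-1}$ is a simple closed curve. Replacing $y$ by $y^{-1}$, we may assume it is $xy$. If $g\geq1$ it is non-separating, since its class in the homology of the closed surface is not zero. Its images under Dehn twists along $\gamma$ are represented by $X(t)Y$, where
$$
X(t)=D^kXD^{-k}=\begin{pmatrix}X_{11}&tX_{12}\\ t^{-1}X_{21}&X_{22}\end{pmatrix},\qquad t=\lambda^{2k}.
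$$
Their traces are
$$
\mathrm{tr}\,X(t)Y=t\,X_{12}Y_{21}+O(1),\qquad |t|\to\infty. \tag{5}
$$
These are unbounded. $\square$

### 4.2 The case $g=0$

**Lemma 3.** *Let $X,Y,Z\in SL_2(\mathbf C)$, with $X_{12}\ne0$, $Y_{21}\ne0$ and $Z\ne\pm I$. Suppose that $Z$ commutes with $X(t)Y$ for infinitely many $t$, or with $YX(t)$ for infinitely many $t$. Then $X$ and $Y$ are antidiagonal, and $Z$ is diagonal.*

*Proof:* Taking inverses reduces the second case to the first. Write $X=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ and $Y=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix}$. Then $Z$ commutes with the three coefficients of
$$
X(t)Y=t\,b\begin{pmatrix}c'&d'\\0&0\end{pmatrix}+\begin{pmatrix}aa'&ab'\\dc'&dd'\end{pmatrix}+t^{-1}c\begin{pmatrix}0&0\\a'&b'\end{pmatrix}.
$$
The first coefficient has distinct eigenvalues, and $e_1$ is one of its eigenvectors. Since $Z$ is not scalar, $Z$ has distinct eigenvalues and the same eigenvectors. These are then eigenvectors of all three coefficients.

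The second coefficient gives $d=0$, so $c\ne0$. The third gives $a'=0$, so $b'\neq0$. The third coefficient is now diagonal and not scalar. Hence $Z$ and all three coefficients are diagonal, which gives $d'=0$ and $a=0$. $\square$

Since $\rho$ is unbounded, there is a curve $\gamma$ whose trace exceeds $M$ in modulus. By Lemma 2(a), both sides are irreducible. If $n=4$, this is the required curve. Let $n\ge5$.

Choose standard generators with
$$
C_1\cdots C_n=I,\qquad C_1\cdots C_r=\rho(\gamma)=D=\mathrm{diag}(\lambda,\lambda^{-1}).
$$
Some $C_i$ with $i\le r$ has a non-zero $(1,2)$ entry. If only one had, the product $D$ would have a non-zero $(1,2)$ entry too. So there are at least two. Braid moves among the first $r$ punctures bring these two matrices, unchanged, to the positions $1$ and $r$. We argue in the same way on the other side, with the $(2,1)$ entry. Thus we may assume
$$
(C_1)_{12},\quad (C_r)_{12},\quad (C_{r+1})_{21},\quad (C_n)_{21}\quad\text{are all non-zero.}
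$$

After $k$ Dehn twists along $\gamma$, the standard generators have images
$$
C_1(t),\dots,C_r(t),\ C_{r+1},\dots,C_n .
$$
Consider the two disjoint curves $\gamma'$ and $\gamma''$, each enclosing two punctures, which are represented by
$$
E'=C_r(t)\,C_{r+1},\qquad E''=C_n\,C_1(t).
$$
By (5), both traces tend to infinity with $|t|$. So for large $|t|$ both curves are loxodromic, and both pairs of pants which they cut off are irreducible.

*The surface between $\gamma'$ and $\gamma''$ has non-abelian image for large $|t|$.* Suppose that the image is abelian for infinitely many $t$. This surface contains $n-4\ge1$ punctures. We may assume that one of them has index $j$ with $r+1<j<n$. Otherwise, conjugate by $D^{-k}$ and exchange both the two sides and $e_1,e_2$.

The matrix $C_j\ne\pm I$ commutes with $E'$ and $E''$. By Lemma 3, the matrices $C_1,C_r,C_{r+1},C_n$ are antidiagonal and $C_j$ is diagonal. The remaining generators commute with $C_j$, so they are diagonal. The image of $\rho$ then lies in $\mathcal N$, a contradiction.

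Fix such a large $t$. Let $S'$ be obtained from $S$ by removing the pair of pants cut off by $\gamma'$, and define $S''$ likewise. Their images $G'$ and $G''$ are irreducible, since each contains the group of the other pair of pants. Both contain the loxodromic element $E'$, and together they generate the image of $\rho$.

If both were elementary, both would preserve the pair of fixed points of $E'$, and so would $\rho$. Hence one of them, say $G'$, is non-elementary. In $S'$, the curve $\gamma''$ is loxodromic and both of its sides are non-abelian. By Lemma 2(b), the restriction to $S'$ is unbounded. Therefore both pieces of $S\setminus\gamma'$ are good.

### 4.3 The case $g\ge1$

We use the following theorem of Biswas, Gupta, Mj and Whang [1]:

> For a surface of genus $g\ge1$ with $n\geq0$ punctures, a semisimple $SL_2(\mathbf C)$-representation whose mapping class group orbit is bounded in the character variety is either unitary, or has $g=1$ and is special dihedral, up to conjugation.

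Special dihedral representations have image in $\mathcal N$. The coordinate ring of the character variety is generated by traces of simple closed curves. Hence *in positive genus every non-elementary representation is unbounded.*

**Step 1: choice of a handle.** There is a non-separating curve $a$ with loxodromic image. Indeed, take a curve whose trace exceeds $M$ in modulus. If it separates, apply Lemma 2.

Complete $a$ to a standard pair $(a,b)$, and let $R$ be the surface outside this handle. Write $A=\mathrm{diag}(\lambda,\lambda^{-1})$. We may assume that
$$
B\notin\mathcal N. \tag{6}
$$
For if $B\in\mathcal N$, then some simple generator $x$ of $\pi_1(R)$ has image outside $\mathcal N$, because $\rho$ is non-elementary. One of $xb$, $x^{-1}b$ is a simple loop crossing $a$ once, and we use it in place of $b$.

**Step 2: the complement of a twisted curve.** Put $b_k=ba^k$. This is the image of $b$ under Dehn twists along $a$, which do not affect $R$. By (6), $B_{ii}\ne0$ for some $i$. For any such $i$, let $k$ tend to $+\infty$ or to $-\infty$, in such a way that $(A^k)_{ii}\to\infty$. Then $B_k=BA^k$ is eventually loxodromic. The complement of $b_k$ has image
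$$
G_k=\langle B_k,\ AB_kA^{-1},\ \rho(\pi_1R)\rangle .
$$
We claim that $G_k$ is eventually non-elementary.

Suppose that $G_k$ fixes a point for infinitely many $k$. It contains the commutator of $A$ and $B$, which is not $\pm I$ by (6) and so has at most two fixed points. Hence the same point $v$ occurs for two values $k\ne k'$. Then $A^{k-k'}$ fixes $v$. So $A$, $B$ and $\rho(\pi_1R)$ all fix $v$, a contradiction.

Suppose instead that $G_k$ preserves the pair of fixed points of $B_k$. Then the loxodromic element $AB_kA^{-1}$ has the same fixed points, so $A$ preserves this pair. The pair must be $\{e_1,e_2\}$, and $B$ is diagonal, against (6). This proves the claim.

If $g\ge2$, the complement of $b_k$ has positive genus and at least three punctures. It is therefore unbounded and not exceptional, hence good. If $(g,n)=(1,1)$, it is an irreducible pair of pants.

**Step 3: the case $g=1$, $n\ge2$.** The complement of $b_k$ is now a sphere, and we must make it unbounded.

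First we arrange that $B_{11}B_{22}\ne0$, in addition to (6). Say $B_{11}\ne0$. The fixed points of $B_k$ converge to the distinct points $Be_1$ and $e_2$. Since $A$ fixes $e_2$, for large $k$ the matrix $A^{-1}$ maps neither fixed point of $B_k$ to the other. So in an eigenbasis of $B_k$, both diagonal entries of $A^{-1}$ are non-zero. It is not diagonal in that basis, by (6). We replace $(a,b)$ by the standard pair $(b_k,a^{-1})$, and diagonalize the new $A$.

Write the relation as $aba^{-1}b^{-1}=c_n\cdots c_1$. Let $\mathcal S$ be the set of products $x=c_j\cdots c_1$, $1\le j<n$, taken over all systems $(c_i)$ obtained by braid moves. For $x\in\mathcal S$, the simple curve $xb_k$ separates the complement of $b_k$ into two parts, with images
$$
\langle B_k,\,C_1,\dots,C_j\rangle,\qquad \langle AB_kA^{-1},\,C_{j+1},\dots,C_n\rangle .
$$
Each is abelian for at most one $k$. Indeed, a non-scalar matrix commuting with $B_k$ and $B_{k'}$ commutes with $A^{k-k'}$. It is then diagonal, and so is $B$, against (6).

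Suppose that $(XB)_{ii}\ne0$ for some $x\in\mathcal S$ and some $i$. Let $k$ tend to infinity in the direction of Step 2 for this $i$. Then both $B_k$ and $XB_k$ are eventually loxodromic. By Step 2 and Lemma 2(b), the complement of $b_k$ is non-elementary and unbounded, hence good.

It remains to exclude the case in which $XB$ is antidiagonal for every $x\in\mathcal S$.

If $n\ge3$, then $c_1$, $c_2$ and $c_2c_1$ belong to $\mathcal S$. Comparing $C_2C_1B$ with $C_1B$ shows that $C_2$ is diagonal. Since $C_2B$ is antidiagonal, so is $B$, against (6).

If $n=2$, then $c_1$, $c_2$ and $c_2c_1c_2^{-1}$ belong to $\mathcal S$. Hence $\Delta=C_1C_2^{-1}$ and $C_2\Delta C_2^{-1}$ are both diagonal. By (6), $C_1,C_2\notin\mathcal N$, so $\Delta=\pm I$. Write $C_2=\varepsilon C_1$ with $\varepsilon=\pm1$, and put $J_2=C_1B$.

Since $J_2$ is antidiagonal, $J_2A^{-1}=AJ_2$. The relation $C_2C_1B=ABA^{-1}$ becomes $\varepsilon C_1J_2=AC_1^{-1}AJ_2$, that is,
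$$
(C_1A^{-1})^2=\varepsilon I .
$$
The matrix $J_1=C_1A^{-1}$ is not $\pm I$, since $C_1\notin\mathcal N$. So $J_1$ is an involution in $PSL_2(\mathbf C)$, as are the antidiagonal matrices $J_2$ and $J_3=J_2A$. In $PSL_2(\mathbf C)$ we obtain
$$
A=J_2J_3,\qquad C_1=C_2=J_1J_2J_3,\qquad B=C_1^{-1}J_2=J_3J_2J_1J_2.
$$
Thus $\rho$ is exceptional, contrary to the hypothesis. Proposition 2 is proved. $\square$

## 5. Proof of Theorem 1 and its Corollary

The representation is unbounded, by hypothesis if $g=0$ and by Section 4.3 if $g\geq1$. Take the lift (A2) and the curves $\gamma_e$ of Proposition 2. Choose $\sigma_e$ with
$$
-2\cos\pi\sigma_e=\mathrm{tr}\,\rho(\gamma_e).
$$
It is not real, since $\rho(\gamma_e)$ is loxodromic, and we may take $\mathrm{Im}\,\sigma_e<0$.

By Lemma 1, each pair of pants carries an equation with the correct monodromy. Its exponent is $\theta_i$ at each original puncture and $\sigma_e$ at each puncture coming from $\gamma_e$. Proposition 1 now gives the equations on the surfaces (3). These surfaces converge to a nodal curve as the $k_e$ tend to infinity, so infinitely many of them are non-isomorphic. $\square$

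### 5.1 Proof of the Corollary

Proposition 2 does not involve (A2), so we have the same curves $\gamma_e$. Let $L=\sum l_j$. Replace $\gamma_1$ by two parallel curves, and put $r$ new punctures in the annulus between them.

A homomorphism to $\{\pm1\}$ can take any signs on the peripheral loops, provided that their product is $1$. By the parity assumption on $L$, there is therefore a lift of $\rho$ with trace $-2\cos\pi\theta_i$ at each $c_i$, and with value $(-1)^{l_j}I$ around the $j$-th new puncture. The traces of the two parallel curves differ by the factor $(-1)^L$. So we may assign them non-real exponents $\sigma$ and $\sigma+L$, and apply Lemma 1 to the pairs of pants as before.

For the annulus, take distinct points $z_j\in\mathbf C^*$. Write $\prod(z-z_j)^{l_j}=\sum_{m=0}^Lq_mz^m$, and put
$$
f(z)=z^\sigma\sum_{m=0}^L\frac{q_m}{\sigma+m}z^m,\qquad\text{so that}\qquad f'(z)=z^{\sigma-1}\prod_j(z-z_j)^{l_j}.
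$$
This developing map has exponents $\sigma$ at $0$, $\sigma+L$ at $\infty$, and $l_j+1$ at $z_j$, and no other singular points. Its monodromy is trivial around the $z_j$ and is $w\mapsto e^{2\pi i\sigma}w$ around $0$. So it realizes the restriction of $\rho$ to the annulus, and Proposition 1 applies. $\square$

## 6. Proof of Theorem 2

Put $C=J_1J_2J_3$. We first note that $C$ is not an involution. Otherwise each of $J_1,J_2,J_3$ would conjugate $J_2J_3=J_1C$ to its inverse. The group would then preserve the fixed points of $J_2J_3$ or, if $J_2J_3=1$, be generated by two involutions. In both cases it would be elementary.

Lift the $J_i$ to $SL_2(\mathbf C)$, where $J_i^2=-I$. Formula (2) gives $ABA^{-1}B^{-1}=-(J_1J_2J_3)^2$. Hence $C_2=-C_1$ in every lift of $\rho$, and
$$
\cos\pi\theta_1=-\cos\pi\theta_2\ne0. \tag{7}
$$
This proves the first assertion.

Now assume that the odd integer is $\pm1$. Changing signs, we may write $\theta_1=\vartheta$ and $\theta_2=\vartheta+1$, where $\vartheta\notin\frac12+\mathbf Z$ by (7). Suppose that $\rho$ is the monodromy of an equation on a torus $X$, with developing map $f_1$.

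The involution $\iota:z\mapsto p_1+p_2-z$ of $X$ exchanges the two punctures. It represents the hyperelliptic mapping class, which is central and does not depend on the complex structure or the marking [6]. The orbifold group of the quotient is the free product of four groups $\langle j_0\rangle,\dots,\langle j_3\rangle$ of order two, and $\pi_1(S)$ is the subgroup of words of even length. The elements
$$
a=j_2j_3,\qquad b=j_3j_2j_1j_2,\qquad c_1=j_0j_1j_2j_3,\qquad c_2=j_0c_1j_0
$$
generate this subgroup. They satisfy $aba^{-1}b^{-1}=c_2c_1$, and $c_1,c_2$ are peripheral, so they are standard generators. Since $\iota$ is central, we may identify them with the generators in (2).

Thus $\rho$ is the restriction of the homomorphism $j_0\mapsto1$, $j_i\mapsto J_i$. The involution $\iota$ acts by conjugation by $j_0$, so it preserves $\rho$. Composing $f_1$ with a lift of $\iota$, we obtain a second developing map $f_2$ on $X$, with the same monodromy and with the two exponents exchanged.

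The expression
$$
W=\frac{(f_1-f_2)^2}{df_1\,df_2}
$$
is invariant under simultaneous Möbius transformations. It is therefore a holomorphic section of $K^{-2}$ on $X\setminus\{p_1,p_2\}$. At each puncture, one map has exponent $\vartheta$ and the other has exponent $\vartheta+1$. We compute the order of $W$ there.

* If $\vartheta\notin\mathbf Z$, the local monodromy has order greater than two. In a suitable coordinate on the target, the two maps are $z^\vartheta$ and $z^{\vartheta+1}$ times non-vanishing holomorphic functions. So $W$ has order $2\vartheta-(2\vartheta-1)=1$.
* If $\vartheta\in\mathbf Z$, the exponents are $m$ and $m+1$ up to sign, with $m\ge0$. By (A1), we may normalize the local monodromy to $w\mapsto w+2\pi i$. The derivatives of the two maps then have poles of orders $m+1$ and $m+2$. Their difference $f_1-f_2$ is single valued, with a pole of order $m+1$. So $W$ has order $(2m+3)-(2m+2)=1$.

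Hence $W$ is a non-zero holomorphic section of $K^{-2}$ on a torus, and it has zeros. This is impossible. $\square$

## 7. Proof of Theorem 3

### 7.1 Sufficiency

Part (a) is contained in Theorem 1. In part (b), the eigenvalues of the $C_i$ have modulus one. By Lemma 2(a), both sides of a loxodromic simple closed curve are irreducible. By Lemma 2(b), $\rho$ is unbounded, and Theorem 1 applies.

### 7.2 Necessity

Let $\rho$ be the monodromy of (1). It is admissible, because the local monodromy is non-trivial when $0\le\theta_i<1$.

*The representation is non-elementary.* This is a classical degree count. Each of the three elementary cases contradicts $\sum\theta_i<2g-2+n$.

* If $\rho$ fixes a point, there is a solution $y$ with scalar monodromy. Its logarithmic derivative defines a meromorphic connection on $K^{-1/2}$, whose residues add up to $1-g$. The residues are $(1\pm\theta_i)/2$ at $p_i$, and positive integers elsewhere. So $1-g\ge\frac12(n-\sum\theta_i)$.
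* If $\rho$ preserves a pair of points, there are solutions $y_1,y_2$ such that $(y_1y_2)^2$ is a single valued section of $K^{-2}$. It vanishes to order at least $2(1-\theta_i)$ at $p_i$. So $4-4g\ge2(n-\sum\theta_i)$.
* If $\rho$ is unitary, then all $\theta_i>0$, and the round metric pulls back to a spherical metric with cone angles $2\pi\theta_i$. Its area is $2\pi(2-2g-n+\sum\theta_i)$, which must be positive.

*The representation is not exceptional.* If $0\le\theta_1,\theta_2<1$, then $\theta_1\pm\theta_2$ can be an odd integer only when $\theta_1+\theta_2=1$. Theorem 2 excludes this case. Part (a) is proved.

*In case (b), some simple closed curve is loxodromic.* Suppose not. The character is a polynomial with rational coefficients in the traces of $c_i$, $c_ic_j$ and $c_ic_jc_k$, for $i<j<k$ [8b]. All these loops represent simple closed curves, so the character is real. Being non-elementary, $\rho$ is conjugate into $PSL_2(\mathbf R)$. We now use the decomposition of Faltings [4] and Goldman [8a].

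Let $\Lambda\subset X\setminus\{p_i\}$ be the set where $f$ takes values in $\mathbf{RP}^1$. It avoids a neighborhood of each puncture:

* If $\theta_i=1/m$, then $f$ is a Möbius image of $z^{1/m}$. It tends to a fixed point of an elliptic element, which is not real.
* If $\theta_i=0$, then $f=\pm(2\pi i)^{-1}\log z$ in suitable coordinates, and $|\mathrm{Im}f|\to\infty$.

So $\Lambda$ is a finite union of disjoint simple closed curves.

On each component of the complement of $\Lambda$, the metric $|df|/|\mathrm{Im}f|$ is a complete hyperbolic orbifold metric. It has a cone point of order $m$ where $\theta_i=1/m$, and a cusp where $\theta_i=0$. The orbifold Euler characteristics of the components add up to $2-n+\sum\theta_i<0$. Hence one component has negative Euler characteristic. It is the quotient of the hyperbolic plane by a finitely generated non-elementary Fuchsian group, and its holonomy is the restriction of $\rho$.

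If $\Lambda\neq\emptyset$, this component has an end of infinite area along a curve of $\Lambda$. Such an end is a funnel, so that simple closed curve has hyperbolic holonomy.

If $\Lambda=\emptyset$, the component is the whole orbifold, which has finite area and $n\ge4$ cone points or cusps. A simple closed curve enclosing exactly two of them then has hyperbolic holonomy.

Both cases contradict the assumption, and part (b) is proved. $\square$
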